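\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title{On finite time blow-up for the kinetic equations of lattice waves and lattice bosons in dimension four and higher.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract}: The four-wave kinetic equation and the bosonic Boltzmann--Nordheim equation on a torus of dimension $d\ge4$ are shown to have solutions, with smooth positive initial data, that blow up in finite time. The result covers the kinetic equations of the discrete nonlinear Schr\"odinger equation, of the Bose--Hubbard model and of the pinned anharmonic crystal. Such data are dense in $L^1$ and exist for every admissible mass and energy. The blow-up is self-similar and leaves a singularity $A|k|^{-\nu}$, with $d-1<\nu<d$, at the bottom of the band. In dimension three the same conclusions are obtained conditionally on the existence of an isotropic self-similar profile.

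\section{Introduction}

On the kinetic time scale, a spatially homogeneous system of weakly interacting waves or bosons on a lattice is governed by
\begin{align}
&\frac{\partial n}{\partial t}(t,k)=\mathcal C(n(t))(k),\qquad t>0,\ k\in\TT,\label{eq}\\
&\mathcal C(n)(k)=\iint_{\TT^2}W\,\delta(\Omega)\big[n_2n_3(n+n_1+q)-nn_1(n_2+n_3+q)\big]dk_2dk_3,\label{coll}\\
&k_1=k_2+k_3-k,\qquad \Omega=\omega(k)+\omega(k_1)-\omega(k_2)-\omega(k_3).\nonumber
\end{align}
Here $\TT=\RR^d/\Lambda$ is a flat torus, $n=n(k)$, $n_j=n(k_j)$, $\omega$ is the dispersion relation and $W=W(k,k_2,k_3)$ is the interaction coefficient. The value $q=0$ gives the wave kinetic, or phonon Boltzmann, equation and $q=1$ gives its quantum version (cf. \cite{Sp,LS,LPV}). In the physical models the mass and the energy
\begin{equation}
\mathcal M(n)=\int_\TT n\,dk,\qquad \mathcal E(n)=\int_\TT\omega n\,dk
\end{equation}
are conserved. This paper addresses the question whether bounded solutions of (\ref{eq}) exist for all time.

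\subsection{Hypotheses and examples.}
Let $\Lambda^*$ be the lattice of frequencies of $\TT$. For a function $f$ on $\TT$ define
\begin{equation}\label{U}
U[f](\lambda,m)=\int_\TT e^{i(m\cdot k-\lambda\omega(k))}f(k)\,dk,\qquad \lambda\in\RR,\ m\in\Lambda^*,
\end{equation}
and $p_\lambda=U[1](\lambda,\cdot)$. Throughout, $d\ge3$ and the following conditions hold.
\begin{itemize}
\item[(H1)] $\omega\in C^\infty(\TT)$, its critical points are nondegenerate, and its minimum is attained at a single point $k_*$.
\item[(H2)] $\int_\RR\|p_\lambda\|^3_{\ell^3(\Lambda^*)}d\lambda<\infty$.
\item[(H3)] $W$ is Lipschitz and nonnegative, and $W(k_*,k_*,k_*)>0$.
\end{itemize}
Condition (H2) is a weak form of the $\ell_3$-dispersivity of Lukkarinen and Spohn \cite{LS}. It gives a meaning to $\delta(\Omega)$ and turns (\ref{eq}) into an ordinary differential equation in $C(\TT)$ (Lemma \ref{Lmeas}). Every continuous datum therefore has a unique maximal solution.

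The main examples are set on $\RR^d/2\pi\mathbb Z^d$:
\begin{align}
&\omega(k)=\varepsilon(k):=\sum_{i=1}^d2(1-\cos k^{(i)}),&&W=\hbox{const},\label{ex1}\\
&\omega(k)=\sqrt{\omega_0^2+\varepsilon(k)},\quad\omega_0>0,&&W=\frac{\hbox{const}}{\omega(k)\omega(k_1)\omega(k_2)\omega(k_3)}.\label{ex2}
\end{align}
The first corresponds to the discrete nonlinear Schr\"odinger equation ($q=0$) and the Bose--Hubbard model ($q=1$). The second corresponds to the pinned crystal with quartic on-site potential. Both satisfy the hypotheses for $d\ge4$, as checked in the Appendix. For (\ref{ex1}) this is also true when $d=3$ (cf. \cite{LS}).

After an affine change of the variable $k$, the addition of a constant to $\omega$ and a rescaling of time, we may and do assume
\begin{equation}\label{norm}
k_*=0,\qquad\omega(k)=|k|^2+O(|k|^3),\qquad W(0,0,0)=1.
\end{equation}
On a torus, $|k|$ denotes the distance to the origin.

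\subsection{Motivation and previous results.}
For $k\in\RR^3$, $\omega=|k|^2$ and radial data, finite time blow-up and condensation were proved by Escobedo and Vel\'azquez \cite{EV1,EV2}; see also Lu \cite{Lu} and, recently, Luo and Liu \cite{LL}. These works use the equation in the variable $|k|^2$, where the cubic term has a sign when tested against convex functions. On a lattice there is no invariant class of radial functions, and this monotonicity is not available.

Escobedo, Germain, La and Menegaki \cite{EGLM} showed that on a torus the entropy maximizers contain a singular part for certain values of the mass and energy. In Section 1.5 of that paper they ask whether singularities appear dynamically, and in particular whether finite time blow-up takes place for suitable dispersion relations. The analogous alternative between global existence and blow-up is left open in \cite{LPV} for kinetic equations on finite lattices. For lattice fermions the solutions are bounded and global \cite{LMS}. We know of no earlier example of blow-up for (\ref{eq}) under (H1)--(H3).

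In the radial three-dimensional problem the blow-up is expected to be self-similar, with an exponent that is not determined by a conservation law \cite{Sv,ST,LLPR,SGMN}. The evidence given in these works is formal and numerical.

\subsection{Strategy and main results.}
Near $k=0$, and for large $n$, the collision operator is approximated by the homogeneous operator on $\RR^d$
\begin{align}
&Q(N)=\Sigma(N)-\Gamma(N)N,\qquad \Sigma(N)(\xi)=\int N_1N_2N_3\,d\sigma^0_\xi,\label{Q}\\
&\Gamma(N)(\xi)=\int(N_1N_2+N_1N_3-N_2N_3)\,d\sigma^0_\xi,\nonumber
\end{align}
where $\xi_1=\xi_2+\xi_3-\xi$ and
$$
d\sigma^0_\xi=\delta\big(|\xi|^2+|\xi_1|^2-|\xi_2|^2-|\xi_3|^2\big)d\xi_2d\xi_3=\delta\big(2(\xi_2-\xi)\cdot(\xi_3-\xi)\big)d\xi_2d\xi_3.
$$
We call {\it profile} a positive, radial, H\"older continuous function $N$ on $\RR^d$, of class $C^1$ away from the origin, such that
\begin{equation}\label{prof}
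\nu N+\xi\cdot\nabla N=Q(N),\qquad\lim_{|\xi|\to\infty}|\xi|^\nu N(\xi)=A,
\end{equation}
for some $\nu\in(d-1,d)$ and $A\in(0,\infty)$. The function $r^{-\nu}N(k/r)$ then solves $\partial_tn=Q(n)$, provided
\begin{equation}\label{r}
r=r(t)=\big(\alpha(T-t)\big)^{1/\alpha},\qquad\alpha=2(\nu-d+1).
\end{equation}

The proof has two parts. In the first, a profile is obtained as a limit of solutions in large balls. The needed compactness comes from the fact that, for $d\ge4$, the number $-\Gamma(N)(0)$ controls a scale invariant norm of $N$, while the conservation of mass bounds it by $d$. In the second part, (\ref{eq}) is solved as a perturbation of the self-similar solution. Away from the origin this perturbation is not small in general: waves near the other critical points of $\omega$ may be scattered by the collapsing peak at a rate comparable to that of the collapse. This part of the linearized operator is however a jump generator, and the maximum principle controls it.

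\begin{theo}\label{Main}
Suppose $d\ge4$, (H1)--(H3) and (\ref{norm}). There is a profile $N$, depending only on $d$, with the following property. Let $b\in C^\infty(\TT)$ be positive. For all small $r_0>0$ there exists $V\in C_c^\infty(\RR^d)$, $V\ge0$, whose supremum and support are bounded independently of $r_0$, such that the solution of (\ref{eq}) with
\begin{equation}\label{data}
n(0,k)=b(k)+r_0^{-\nu}V(k/r_0)
\end{equation}
blows up at $T=r_0^\alpha/\alpha$. More precisely, there are $C,\gamma>0$ such that, for $0\le t<T$ and $r$ given by (\ref{r}),
\begin{align}
&\sup_{k\in\TT}\big|r^\nu n(t,k)-N(k/r)\big|\le Cr^\gamma,\label{M1}\\
&0<n(t,k)\le C(r+|k|)^{-\nu},\qquad\forall k\in\TT.\label{M2}
\end{align}
For small $k\neq0$ the limit $n(T,k)=\lim_{t\uparrow T}n(t,k)$ exists, and
\begin{equation}\label{M3}
\lim_{k\to0}|k|^\nu n(T,k)=A.
\end{equation}
If $d=3$ and a profile exists, the same conclusions hold.
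\end{theo}

\begin{cor}\label{Cor}
Suppose $d\ge4$ and (H1)--(H3), and let $T_0>0$.

\noindent(i) The smooth positive data whose solution blows up before $T_0$ are dense among the nonnegative functions of $L^p(\TT)$, for $1\le p<d/\nu$.

\noindent(ii) If $\mathcal M_0>0$ and $\min\omega<\mathcal E_0/\mathcal M_0<\max\omega$, there is such a datum with mass $\mathcal M_0$ and energy $\mathcal E_0$.
\end{cor}

\subsection{Remarks.}
\subsubsection{The scope of the result.}
By Corollary \ref{Cor}, blow-up is not restricted to the values of the mass and energy for which the entropy maximizer is singular. By (\ref{M2}), the solution remains bounded away from $k=0$ and no Dirac mass has formed at time $T$.

We do not prove that these solutions are stable, that all supercritical data blow up, or that a condensate appears after $T$. Nor do we settle the case $d=3$. There $\Gamma(N)(0)$ vanishes for every bounded, compactly supported radial $N$, and our construction of the profile breaks down. Theorem \ref{Main} reduces that case to the existence of the radial profile computed numerically in \cite{LLPR,SGMN}.

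\subsubsection{Related techniques.}
The Fourier construction of the collision measure follows \cite{LS,LMS}. Weighted $L^\infty$ bounds for $Q$ on $\RR^3$ are due to \cite{GIT}. Fixed point constructions of self-similar profiles are classical for coagulation equations \cite{EMR}. The comparison of a collision operator with its homogeneous part, and the maximum principle given by its jump form, are used in \cite{E} for a linearized three-wave equation. Localizing a profile at the cost of finitely many conditions on the data, and coupling an inner and an outer equation, are familiar for parabolic problems \cite{CRS,DPW}.

\section{The collision operator.}
The estimates of this Section compare the collision measure on the torus with $\sigma^0_\xi$, uniformly in the scale.

Fix a smooth radial $\phi$ with $\1_{|\xi|\le1}\le\phi\le\1_{|\xi|\le2}$. By (H1) there is $c_0>0$ such that $\nabla^2\omega$ is invertible wherever $|\nabla\omega|\le2c_0$. Fix $\rho_0\in(0,1)$ so small that the ball $|k|\le10\rho_0$ embeds in $\TT$ and that $|\nabla^2\omega-2I|\le1/2$ and $|\nabla\omega|\le c_0/2$ on this ball.

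Let $\sigma_k=\delta(\Omega)dk_2dk_3$, as defined in Lemma \ref{Lmeas} below. For $0<r\le1$ and $\xi\in\TT_r=r^{-1}\TT$, let $\sigma_\xi^r$ be $r^{2-2d}$ times the image of $\sigma_{r\xi}$ under $k_j\mapsto\xi_j=k_j/r$, and let $W_r=W(r\xi,r\xi_2,r\xi_3)$. Put $\TT_0=\RR^d$. The letters $i,j,l$ denote the indices $1,2,3$ in some order, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

\begin{prop}\label{P1}
Let $\mu>d-1$, $w=\langle\xi\rangle^{-\mu}$ and $\Pi=w_1w_2+w_1w_3+w_2w_3$. There are $C,\kappa>0$ such that the following holds for $0\le r\le1$, $\xi\in\TT_r$ and $R\ge1$.

\noindent(i) On the support of $\sigma^r_\xi$, $\ w_1w_2w_3\le Cw\Pi$ and $w_2w_3\le Cw(w_2+w_3)$.

\noindent(ii) One has
$$
\int\Pi\,d\sigma^r_\xi\le C,\qquad\int_{|\xi_i|+|\xi_j|\ge R}w_iw_j\,d\sigma^r_\xi\le CR^{-\kappa},\qquad\int w_i\,d\sigma^r_\xi\le Cr^{1-d}\quad(r>0).
$$
(iii) If $r|\xi|\le\rho_0$, then
$$
\int\Pi\,d\sigma^r_\xi\le C\langle\xi\rangle^{-\kappa},\qquad\int_{\max(|\xi|,|\xi_1|,|\xi_2|,|\xi_3|)\ge R}\Pi\,d\sigma^r_\xi\le CR^{-\kappa}.
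$$
(iv) Let $\beta\in(0,1)$, on which $C$ and $\kappa$ may now depend, and let $2rR\le\rho_0$. Suppose that $f_1,f_2,f_3$ are continuous, supported in $|\xi|\le R$ and bounded by $1$, and that one of them has $\beta$-H\"older seminorm at most $1$. Then, for $|\xi|\le R$,
$$
\Big|\int f_1f_2f_3\,W_r\,d\sigma^r_\xi-\int f_1f_2f_3\,d\sigma^0_\xi\Big|\le CR^Cr^\kappa,
$$
where $f_j$ is evaluated at $\xi_j$. On $|\xi|\le R$ the second integral has a modulus of continuity depending only on $R$, $\beta$ and $d$.
\end{prop}

The proof rests on two Lemmas. Let $\delta_\epsilon(s)=(2\pi)^{-1}\int e^{i\lambda s-\epsilon\lambda^2}d\lambda$.

\begin{lem}\label{Lmeas}
As $\epsilon\to0$, $\delta_\epsilon(\Omega)dk_2dk_3$ converges weakly to a nonnegative measure $\sigma_k$ supported in $\{\Omega=0\}$. The map $k\mapsto\sigma_k$ is bounded and weakly continuous. Consequently $\mathcal C$ is a continuous polynomial map of $C(\TT)$ into itself.
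\end{lem}
\begin{proof}
For continuous $f_j$, with $f_1$ real, put $I(\lambda)=\iint e^{i\lambda\Omega}f_1f_2f_3\,dk_2dk_3$. Up to the factor $e^{i\lambda\omega(k)}$ this is a convolution of three functions, whence
\begin{equation}\label{I}
|I(\lambda)|\le C\sum_{m\in\Lambda^*}\big|U[f_1]\,U[f_2]\,U[f_3]\big|(\lambda,m).
\end{equation}
If $f_1=1$ and $f_2,f_3$ are characters, the right hand side is at most $C\|p_\lambda\|_{\ell^3}^3$. By (H2), $\iint\delta_\epsilon(\Omega)f_2f_3$ then converges, uniformly in $k$, to $(2\pi)^{-1}\int I\,d\lambda$. In particular the total masses are bounded. The Lemma follows from the density of trigonometric polynomials.
\end{proof}

The measure $\sigma^0_\xi$ has two explicit disintegrations.
\begin{itemize}
\item[(D1)] Given $\xi_2=p$, the points $\xi_3$ and $\xi_1$ run over the hyperplanes orthogonal to $p-\xi$ through $\xi$ and through $p$ respectively. The same holds with $2$ and $3$ exchanged.
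\item[(D2)] Given $\xi_1=p$, the points $\xi_2$ and $\xi_3$ are antipodal on the sphere with diameter $[\xi,p]$.
\end{itemize}
In both cases the measure is $(2|p-\xi|)^{-1}dp$ times surface measure.

\begin{lem}\label{Lpair}
For $0\le r\le1$ and $x,y>0$,
\begin{align}
&\sigma^r_\xi\big(|\xi_i|\le x,\ |\xi_j|\le y\big)\le C(xy)^{d-1},\label{pair1}\\
&\sigma^r_\xi\big(|\xi_i|\le x,\ |\xi_j|\le x\big)\le Cx^{2d-1}|\xi|^{-1}\quad\hbox{if }\ r|\xi|\le\rho_0.\label{pair2}
\end{align}
\end{lem}
\begin{proof}
If $r=0$, (D1) and (D2) bound the left hand side of (\ref{pair1}) by $Cy^{d-1}\int_{|p|\le x}|p-\xi|^{-1}dp$, which gives both estimates. For $r>0$ it is enough, by scaling, to take $r=1$.

1. Proof of (\ref{pair1}). We may assume $x\le y\le{\rm diam}\,\TT$ and, since $\sigma_k$ has bounded mass, $x\le\rho_0$. Take $f_i=\phi(\cdot/x)$ and $f_l=1$. Take $f_j=\phi(\cdot/y)$ if $y\le\rho_0$, and $f_j=1$ otherwise. It suffices to bound $\int|I|\,d\lambda$. Since $|I|\le C(xy)^d$, the range $|\lambda|\le(xy)^{-1}$ contributes at most $C(xy)^{d-1}$. For larger $|\lambda|$ we split the sum in (\ref{I}).

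The inequality $\|\hat h\|_{\ell^1}\le C\|h\|_{L^2}^{1/2}\|h\|_{H^d}^{1/2}$ and the bound $\|e^{-i\lambda\omega}f_i\|_{H^d}\le Cx^{d/2}(x^{-1}+x|\lambda|)^d$ give
$$
\|U[f_i](\lambda)\|_{\ell^1}\le C(1+x^2|\lambda|)^{d/2}.
$$
For $|m|\le c_0|\lambda|$ all the critical points of the phase in (\ref{U}) are uniformly nondegenerate, so $|p_\lambda(m)|\le C|\lambda|^{-d/2}$ by stationary phase. The same bound holds for $U[\phi(\cdot/2\rho_0)]$ and all $m$. When $y\le\rho_0$, $U[f_j]$ is the convolution of this last sequence with the Fourier coefficients of $f_j$, which are bounded in $\ell^1$. In both cases the terms with $|m|\le c_0|\lambda|$ contribute at most
$$
C\int_{(xy)^{-1}}^\infty(1+x^2\lambda)^{d/2}\lambda^{-d}d\lambda\le C(xy)^{d-1}+Cx^{2d-2}\le C(xy)^{d-1}.
$$
For $|m|>c_0|\lambda|$ the gradient of the phase has modulus at least $|m|/2$ on the support of $f_i$. Integrating by parts $d$ times, $|U[f_i]|\le Cx^d(x|m|)^{-d}\le C|\lambda|^{-d}$. The two other factors in (\ref{I}) are bounded in $\ell^2$, so these terms also contribute at most $C(xy)^{d-1}$.

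2. Proof of (\ref{pair2}). By (\ref{pair1}) we may assume $x\le c|k|$ with $c$ small. Fix $k_i$ with $|k_i|<2x$ and regard $\Omega$ as a function of $k_j$, $|k_j|<2x$. Its gradient is $\pm(\nabla\omega(k_j)-\nabla\omega(k_l))$, and $k_l$ is within distance $4x$ of $k$ or of $-k$. Hence the derivative of $\Omega$ in the direction of $k$ has modulus at least $|k|$. The integral of $\delta_\epsilon(\Omega)$ along each chord in that direction is then at most $|k|^{-1}$. Integrate in the remaining $2d-1$ variables and let $\epsilon\to0$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Proposition \ref{P1}]
The momentum relation gives $\max_j|\xi_j|\ge|\xi|/3$. Since $\omega(k)$ is comparable to $|k|^2$ on the whole of $\TT$, the relation $\Omega=0$ gives
\begin{equation}\label{geo}
\max(|\xi_2|,|\xi_3|)\ge c|\xi|.
\end{equation}
This proves (i). Property (ii) follows by summing (\ref{pair1}) over dyadic $x,y\ge1$, with $y={\rm diam}\,\TT_r$ for the last bound.

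{\it Proof of (iii).} By (\ref{pair2}) and (ii), $\int\Pi\,d\sigma^r_\xi\le Cx^{2d-1}|\xi|^{-1}+Cx^{-\kappa}$ for all $x\ge1$. This gives the first bound, with a smaller $\kappa$, and hence the second when $|\xi|\ge R/3$. If $|\xi|<R/3$ and some $|\xi_j|\ge R$, then $|\xi_i|+|\xi_{i'}|\ge2R/3$ for every pair $i\neq i'$, and (ii) applies.

{\it Proof of (iv).} By (\ref{pair1}), replacing $W_r$ by $1$ costs $CrR^{2d-1}$, and mollifying the H\"older factor $f_j$ at a scale $\eta\le1$ costs $C\eta^\beta R^{2d-2}$. All the supports lie in a coordinate ball. We may therefore compute in $\RR^d$ with the dispersion relation $\omega_r(\xi)=r^{-2}\omega(r\xi)=|\xi|^2+O(r|\xi|^3)$. Let $I_r(\lambda)$ be the corresponding integral, and define $U[\cdot]$ by (\ref{U}) with $\omega_r$ and $m\in\RR^d$.

By scaling and stationary phase, $|U[\phi(r\,\cdot/\rho_0)]|\le C|\lambda|^{-d/2}$ uniformly in $r$. By convolution, $|U[f_j]|\le C\|\hat f_j\|_{L^1}|\lambda|^{-d/2}$, and this also holds for $r=0$. Use the analogue of (\ref{I}), with Plancherel's identity for the two other factors. Together with a direct comparison of the phases, this gives
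$$
|I_r|+|I_0|\le C(R/\eta)^C|\lambda|^{-d/2},\qquad|I_r-I_0|\le CR^{2d+3}r|\lambda|.
$$
Thus $\int|I_r-I_0|\,d\lambda\le C(R/\eta)^Cr^{1/5}$. The estimate follows by taking for $\eta$ a small power of $r$.

Finally, use $\xi_i,\xi_l$ as integration variables, so that $\xi$ appears only in the phase and in the mollified factor. Then $|\nabla_\xi I_0|\le C(R/\eta)^C(1+|\lambda|)$. With the decay of $I_0$ and the mollification error, this gives the modulus of continuity.
\end{proof}

\section{Existence of the profile $N$.}
\begin{theo}\label{Tprof}
If $d\ge4$, there exists a profile.
\end{theo}

In this Section $d\ge4$. The functions $N$ are radial and nonnegative, and are also viewed as functions of $\rho=|\xi|$. We write
\begin{align*}
&g(\rho)=\rho^{d-1}N(\rho),\qquad\bar g(\rho)=\sup_{x\ge\rho}g(x),\qquad\mathcal G=\sum_{j\in\mathbb Z}\Big(\int_{2^j}^{2^{j+1}}g(x)\frac{dx}x\Big)^2,\\
&\mathcal D(\rho)=\iint_{x<y}\frac x{\max(y,\rho)}\,g(x)g(y)\frac{dx\,dy}{xy}.
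\end{align*}
By Young's inequality for sequences, $\mathcal D\le C\mathcal G$. If $\mathcal G<\infty$, then $\mathcal D(\rho)$ decreases to $0$ as $\rho\to\infty$.

\begin{lem}\label{Lker}
There is a kernel $K$ such that, whenever the integrals in (\ref{Q}) converge absolutely,
\begin{equation}\label{GK}
\Gamma(N)(\rho)=\iint_{x<y}K(\rho,x,y)\,g(x)g(y)\frac{dx\,dy}{xy}.
\end{equation}
With $\psi(s)=(1-s^2)_+^{(d-3)/2}$, it satisfies
\begin{align}
&K(0,x,y)=-c\big(1-\psi(x/y)\big),\quad c>0,\qquad|K(\rho,x,y)|\le\frac{Cx}{\max(y,\rho)},\label{K1}\\
&|K(\rho,x,y)-K(0,x,y)|\le C(x/y)^{1/2}(\rho/y)^{1/4}.\label{K2}
\end{align}
If $\mathcal G<\infty$ and $\Gamma$ is defined by (\ref{GK}), then
\begin{align}
&-\Gamma(0)\ge c\,\mathcal G,\qquad\int_0^\infty\Gamma_+(\rho)\frac{d\rho}\rho\le C\mathcal G,\label{G1}\\
&|\Gamma(\rho)|\le C\mathcal D(\rho),\qquad\rho^{d-1}\Sigma(\rho)\le C\mathcal D(\rho)\,\bar g(\rho/3).\label{G2}
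\end{align}
\end{lem}
\begin{proof}
The integral of $N$ over a hyperplane at distance $h$ from the origin is $|S^{d-2}|\int\psi(h/y)g(y)\,dy/y$. By (D1), the image of $\sigma^0_\xi$ under $(x,y)=(|\xi_i|,|\xi_j|)$ is therefore absolutely continuous. On $x<y$ its density is $c_dK_{ij}(xy)^{d-2}$, where
\begin{align*}
&K_{23}=K_{32}={\rm Av}_{|p|=x}\,\frac x{|p-\xi|}\psi\Big(\frac{\xi\cdot e}y\Big),\qquad K_{21}=K_{31}={\rm Av}_{|p|=x}\,\frac x{|p-\xi|}\psi\Big(\frac{p\cdot e}y\Big),\\
&K_{12}=K_{13}={\rm Av}_{|p|=y}\,\frac y{|p-\xi|}\psi\Big(\frac{p\cdot e}x\Big),\qquad e=\frac{p-\xi}{|p-\xi|},
\end{align*}
and ${\rm Av}$ is the mean over the sphere. Hence (\ref{GK}) holds with $K=2c_d(K_{21}+K_{12}-K_{23})$, and the value at $\rho=0$ follows.

Note that ${\rm Av}_{|p|=x}|p-\xi|^{-1}\le C/\max(x,\rho)$. We claim that
\begin{equation}\label{Kij}
K_{ij}\le C\min(1,x/\rho).
\end{equation}
Only $K_{12}$ with $x\le\rho/2$ needs an argument. On a sphere with radius $R$ and center at distance $D$ from the origin, the modulus $y$ has density at most $|S^{d-2}|(R/D)y^{d-2}$. For the sphere in (D2), $R/D=|p-\xi|/|p+\xi|\le3$, and the claim follows.

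Since $|p\cdot e|\le x$ and $|\xi\cdot e|\le\rho$ in $K_{21}$ and $K_{23}$, and $|1-\psi(s)|\le C\min(1,|s|)$,
$$
|K_{21}-K_{23}|\le\frac{Cx}{\max(x,\rho)}\min\Big(1,\frac{\max(x,\rho)}y\Big)=\frac{Cx}{\max(y,\rho)}.
$$
In $K_{12}$, the line through $p$ and $\xi$ passes within distance $\rho$ of the origin, so $(p\cdot e)^2\ge y^2-\rho^2$. For $\rho\le y/2$ this gives $K_{12}\le C(\rho/y)\1_{x>y/2}$. For $\rho>y/2$ we use (\ref{Kij}). This proves (\ref{K1}).

Next, $|K(\rho,x,y)-K(0,x,y)|\le C(\rho/y)^{1/2}$. If $\rho\ge x/2$ this follows from (\ref{K1}). If $\rho<x/2$, then $K_{12}\le C\rho/y$. Moreover, for $|p|=x$ one has $|p\cdot e-x|\le2\rho$ and $x/|p-\xi|=1+O(\rho/x)$. The bound then follows from $|1-\psi(x/y)|\le Cx/y$ and the $\frac12$-H\"older continuity of $\psi$. Taking the geometric mean with the bound $Cx/y$ from (\ref{K1}) gives (\ref{K2}).

The first inequality in (\ref{G1}) is obtained by keeping only the pairs $x,y$ in the same dyadic interval, for which $1-\psi(x/y)\ge1-\psi(1/2)>0$. Since $K(0,x,y)\le0$, (\ref{K1}) and (\ref{K2}) give $K_+\le C(x/y)^{1/2}\min(\rho/y,y/\rho)^{1/4}$, and the second inequality follows.

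The bound on $\Gamma$ in (\ref{G2}) is immediate. In $\Sigma$, let $x<y$ be the two smaller of the moduli $|\xi_j|$. The largest is at least $\max(y,\rho/3)$, so the corresponding factor is at most $C\bar g(\rho/3)\max(y,\rho)^{1-d}$. We conclude by (\ref{Kij}) and $\min(1,x/\rho)\min(1,\rho/y)\le x/\max(y,\rho)$.
\end{proof}

Set $\tilde\Gamma=\Gamma-\Gamma(0)$. Functions on $[0,L]$ are extended by zero.

\begin{lem}\label{Lhol}
Let $L\ge1$ and $N\in C([0,L])$. Suppose $0\le N\le C_0\langle\rho\rangle^{1-d}$, and $|N(\rho)-N(\rho')|\le C_0|\log(\rho/\rho')|$ on $(0,L]$. Then $\Sigma$ and $\Gamma$ are continuous and, for $\rho\le1$,
$$
\Sigma(\rho)\le C,\qquad|\Sigma(\rho)-\Sigma(0)|+|\tilde\Gamma(\rho)|\le C\rho^\beta,
$$
where $\beta=1/(2d+1)$ and $C$ depends only on $C_0$ and $d$.
\end{lem}
\begin{proof}
Write
\begin{equation}\label{Sab}
\Sigma(\xi)=\int N(\xi+a)N(\xi+a')N(\xi+a+a')\,\delta(2a\cdot a')\,da\,da',
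\end{equation}
and similarly for $\Gamma$. Continuity follows by dominated convergence, because the sets $|\xi_j|=L$ are null. The bound on $\tilde\Gamma$ follows from (\ref{K2}) and $g\le C\min(1,\rho^{d-1})$.

In (\ref{Sab}) the pair $(|a|,|a'|)$ has density $c_d(|a||a'|)^{d-2}$. For $\rho\le1$ the integral is thus bounded, and the region $|a+a'|\ge R\ge1$ contributes at most $C/R$. In the complementary region each of $|a|$, $|a'|$, $|a+a'|$ has density at most $CR^{d-1}s^{d-2}\1_{s\le R}$. Moreover
$$
|N(\xi+p)-N(p)|\le C\rho/|p|+C\1_{||p|-L|\le\rho}.
$$
Hence $|\Sigma(\rho)-\Sigma(0)|\le C(R^{2d}\rho+R^{-1})$, and we choose $R=\rho^{-\beta}$.
\end{proof}

\begin{lem}\label{Ltrunc}
For every $L\ge1$ there are $\theta\ge0$ and $N\in C([0,L])\cap C^1((0,L])$, with $N\ge0$ and $\max N=1$, such that
\begin{equation}\label{trunc}
\rho N'+\big(\theta+\tilde\Gamma(N)\big)N=\Sigma(N)\quad\hbox{on }(0,L],\qquad\theta N(0)=\Sigma(N)(0).
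\end{equation}
\end{lem}
\begin{proof}
By (\ref{pair1}) there is $C_L$ such that $\Sigma(N)$ and $|\Gamma(N)|$ are at most $C_L$ whenever $0\le N\le\1_{[0,L]}$. Let $\mathcal K$ be the closed convex set of the $N\in C([0,L])$ such that
$$
0\le N\le1,\qquad|N(\rho)-N(\rho')|\le(6C_L+2)|\log(\rho/\rho')|.
$$
Fix $\eta\in(0,1]$. For $N\in\mathcal K$, Lemma \ref{Lhol} gives $\int_0^L|\tilde\Gamma(N)|\,d\rho/\rho<\infty$. For $\theta>0$, the only bounded solution of
$$
\rho H'+\big(\theta+\tilde\Gamma(N)\big)H=\Sigma(N)+\eta
$$
is therefore the positive continuous function
$$
H_\theta(\rho)=\int_0^1s^{\theta-1}\exp\Big(-\int_{s\rho}^\rho\tilde\Gamma(N)(x)\frac{dx}x\Big)\big(\Sigma(N)(s\rho)+\eta\big)\,ds.
$$
Its maximum is a continuous, strictly decreasing function of $\theta$, and lies between $\eta/\theta$ and $C/\theta$. It equals $1$ for exactly one $\theta\ge\eta$. For this $\theta$ define $\mathcal TN=H=H_\theta$.

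At a maximum point of $H$ one has $\rho H'\ge0$, this quantity being $0$ at $\rho=0$. Hence $\theta\le3C_L+1$, then $|\rho H'|\le6C_L+2$, and $H\in\mathcal K$. The function $v=H-H(0)$ vanishes at $0$ and solves
\begin{equation}\label{v}
\rho v'+\theta v=\Sigma(N)-\Sigma(N)(0)-\tilde\Gamma(N)H=O(\rho^\beta).
\end{equation}
Thus $|v|\le C\rho^\beta$, uniformly in $N$, $\theta$ and $\eta$, and $\mathcal T\mathcal K$ is relatively compact.

If $N_m\to N$ in $\mathcal K$, then $\Sigma(N_m)$ and $\Gamma(N_m)$ converge uniformly. Every limit point of the pairs $(\theta_m,\mathcal TN_m)$ solves the normalized problem associated with $N$, whose solution is unique. So $\mathcal T$ is continuous, and it has a fixed point by Schauder's theorem. The fixed points are equicontinuous and the values of $\theta$ are bounded, uniformly in $\eta$. Letting $\eta\to0$ along a subsequence gives (\ref{trunc}).
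\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{Tprof}]\hfill

1. Bounds independent of $L$. Let $(\theta_L,N_L)$ be given by Lemma \ref{Ltrunc} and put $\nu_L=\theta_L-\Gamma(N_L)(0)\ge0$. Then $\nu_LN_L+\xi\cdot\nabla N_L=Q(N_L)$ in $|\xi|<L$.

The measure $d\xi\,d\sigma^0_\xi$ is invariant under the symmetries of the rectangle with vertices $\xi,\xi_2,\xi_1,\xi_3$. Hence the four monomials of $Q$ have the same integral, and $\int_{\RR^d}Q(N_L)=0$. Outside the ball $Q(N_L)=\Sigma(N_L)\ge0$. It follows that
$$
(\nu_L-d)\int N_L\,d\xi+|S^{d-1}|L^dN_L(L)=\int_{|\xi|<L}Q(N_L)\,d\xi\le0.
$$
So $\nu_L\le d$, and by (\ref{G1})
\begin{equation}\label{apriori}
\theta_L+c\,\mathcal G(N_L)\le d.
\end{equation}
Omitting the index $L$, we deduce from (\ref{G2}) that
\begin{equation}\label{geq}
\rho g'+(\nu-d+1)g=\rho^{d-1}\Sigma-\Gamma g=O\big(\mathcal D(\rho)\bar g(\rho/3)\big).
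\end{equation}
In particular $|\rho g'|\le C\max g$. Thus $g\ge\frac12\max g$ on some interval $[(1-c)\rho_*,\rho_*]$, and (\ref{apriori}) gives $\max g\le C$. Consequently $N_L\le C\langle\rho\rangle^{1-d}$ and $|\rho g'|\le C$.

Now $\Sigma(N_L)\le C$, by (\ref{Sab}) for $\rho\le1$ and by (\ref{G2}) for $\rho\ge1$. Hence $|\rho N_L'|\le C$. Lemma \ref{Lhol} then applies with a constant independent of $L$, and (\ref{v}) gives $|N_L(\rho)-N_L(0)|\le C\rho^\beta$.

2. The limit $L\to\infty$. Along a subsequence, $\theta_L\to\theta$ and $N_L\to N$ uniformly. The limit satisfies $\max N=1$ and all the bounds of the first step, and so it is H\"older continuous. By Fatou's lemma $\mathcal G(N)<\infty$. For the moment we define $\Gamma(N)$ by (\ref{GK}).

By dominated convergence in (\ref{Sab}), and in (\ref{GK}) with the majorant (\ref{K2}), $\Sigma(N_L)\to\Sigma(N)$ and $\tilde\Gamma(N_L)\to\tilde\Gamma(N)$ locally uniformly. Thus (\ref{trunc}) holds on $(0,\infty)$. Put $\nu=\theta-\Gamma(N)(0)$. Then (\ref{geq}) holds, and $\nu\le d$ by Fatou's lemma.

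3. The behavior at infinity. Put $a=\nu-d+1$. Since $g\not\equiv0$ and $\rho g'\ge-(a+\Gamma_+)g$, (\ref{G1}) gives
\begin{equation}\label{low}
g(\rho)\ge c\rho^{-a}\quad\hbox{for large }\rho.
\end{equation}
On the other hand $g(\rho)\to0$, because $\mathcal G<\infty$ and $|\rho g'|\le C$. Therefore $a>0$.

Integrating (\ref{geq}) we obtain, for $M>1$,
$$
\bar g(M\rho)\le\big(M^{-a}+C\mathcal D(\rho)\big)\bar g(\rho/3).
$$
For $M$ large, and then $\rho$ large, the factor in parentheses is at most $(3M)^{-3a/4}$. By iteration, $\bar g(\rho)=O(\rho^{-3a/4})$. Since $x/\max(y,\rho)\le(x/y)(y/\rho)^{a/2}$, it follows that $\mathcal D(\rho)=O(\rho^{-a/2})$. The right hand side of (\ref{geq}) is then $O(\rho^{-5a/4})$, so $\rho^ag=\rho^\nu N$ has a finite limit $A$. By (\ref{low}), $A>0$. By Proposition \ref{P1} with $\mu=\nu$, the integrals in (\ref{Q}) converge absolutely, and (\ref{prof}) holds.

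4. Conclusion. Suppose $\nu=d$. By Proposition \ref{P1} (i) and (iii), each term of $Q(N)$ is $O(\langle\xi\rangle^{-d-\kappa})$, and so $\int Q(N)=0$ as in the first step. But $\int_{|\xi|<R}Q(N)=|S^{d-1}|R^dN(R)\to|S^{d-1}|A>0$. Hence $\nu<d$.

Finally $\theta N(0)=\Sigma(0)>0$ by (\ref{low}). So $N(0)>0$, and $\rho N'\ge-CN$ shows that $N$ is positive everywhere.
\end{proof}

\section{Construction of the solution $n$.}
From now on $d\ge3$ and $N$ is any profile. Fix $\mu\in(d-1,\nu)$ and $w=\langle\xi\rangle^{-\mu}$. We use the time variable $\tau=-\log r$, for which $d\tau/dt=r^{-\alpha}$, and put $\tau_0=-\log r_0$. Functions of $k\in\TT$ and of $\xi=k/r\in\TT_r$ are identified. With $F=r^\nu n$, equation (\ref{eq}) becomes
\begin{equation}\label{eqtau}
r^\nu\frac{\partial n}{\partial\tau}=\mathcal C_r(F):=Q_r(F)+qr^\nu\int(F_2F_3-FF_1)W_r\,d\sigma^r_\xi,
\end{equation}
where the derivative is taken at fixed $k$, and $Q_r$ is defined as $Q$ with $W_rd\sigma^r_\xi$ in place of $d\sigma^0_\xi$.

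\begin{prop}\label{P2}
There are $C,\gamma>0$ with the following property. If $b$ ranges over a bounded subset of $C(\TT)$ and $r_0$ is small enough, there exists $V\in C_c^\infty(\RR^d)$, with $0\le V\le C\1_{|\xi|\le C}$, such that the solution with datum (\ref{data}) exists for all $\tau\ge\tau_0$ and
\begin{equation}\label{close}
|F(\tau,\xi)-N(\xi)|\le Ce^{-\gamma(\tau-\tau_0)}w(\xi),\qquad\xi\in\TT_r.
\end{equation}
For fixed $r_0$, the map $b\mapsto V$ is continuous in the uniform norms.
\end{prop}

\subsection{The linearized operator.}
Let $X$ be the space of continuous $u$ on $\RR^d$ such that $u/w\to0$ at infinity, with $\|u\|_X=\|u/w\|_\infty$. It contains $N$, and $C_c^\infty$ is dense in it. The operator
$$
\mathcal Lu=-\xi\cdot\nabla u-\nu u+DQ(N)u
$$
is a bounded perturbation of a generator of dilations, by Proposition \ref{P1}. It generates a strongly continuous semigroup $S(\tau)$ on $X$.

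\begin{lem}\label{Llin}
There are $\gamma_0>0$ and a finite rank projection $P$, commuting with $S$, such that $S$ is invertible on $PX$ and
$$
\|S(\tau)(1-P)\|\le Ce^{-\gamma_0\tau},\qquad\|S(-\tau)P\|\le C(1+\tau)^C,\qquad\forall\tau\ge0.
$$
\end{lem}
\begin{proof}
Write $DQ(N)u=-\Gamma(N)u+\mathcal Ru$, where $\mathcal R$ collects the terms in which $u$ is integrated. Each of them also contains an integrated factor $N$. By Proposition \ref{P1} (i) and (iii), inserting $\phi(\cdot/R)$ in the four variables $\xi,\xi_1,\xi_2,\xi_3$ changes $\mathcal R$ by $O(R^{-\kappa})$ in operator norm. The truncated operator is compact by (iv) and Ascoli's theorem. Hence $\mathcal R$ is compact.

The semigroup generated by $\mathcal L-\mathcal R$ is explicit, and its norm is at most
$$
\sup_\xi\exp\Big(-\int_0^\tau h(e^{-s}\xi)\,ds\Big),\qquad h(\xi)=\nu+\Gamma(N)(\xi)-\mu\frac{|\xi|^2}{\langle\xi\rangle^2}.
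$$
The function $h$ is continuous and tends to $\nu-\mu>0$ at infinity. By (\ref{prof}), $\xi\cdot\nabla N$ has a limit at the origin, which vanishes because $N$ is bounded. Thus $h(0)=\Sigma(N)(0)/N(0)>0$. So $h\ge c>0$ outside an annulus, in which each trajectory $e^{-s}\xi$ spends a bounded time. This semigroup therefore decays exponentially.

We now use two standard facts (\cite{EN}, Sections IV.2 and V.3). A compact perturbation of the generator leaves the essential growth bound unchanged. If that bound is negative, the spectrum in ${\rm Re}\,\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the kernel of their spectral projection. We take for $P$ this projection, which preserves real functions.
\end{proof}

\subsection{The inner and outer equations.}
Let $\chi=\phi(6k/\rho_0)$. We look for a solution of the form
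\begin{equation}\label{ansatz}
F=\chi\,(N+u)+r^\nu z,\qquad u(\tau)\in X,\quad z(\tau)\in C(\TT),
\end{equation}
and measure the unknowns by $|(u,z)|_\tau=\|u\|_X+r^{\nu-\mu}\|z\|_\infty$. Since $r^\mu\le Cw$ on $\TT_r$, one has $|F-\chi N|\le C|(u,z)|_\tau\,w$. With $\bar N=\chi N$, define
\begin{align*}
&J_\tau z=\int\big[\bar N_1\bar N_3(z_2-z)+\bar N_1\bar N_2(z_3-z)\big]W_r\,d\sigma^r_\xi,\\
&E_\tau(u,z)=\mathcal C_r(F)-\chi\big(Q(N)+DQ(N)u\big)-r^\nu J_\tau z.
\end{align*}
Consider the system
\begin{equation}\label{sys}
\frac{\partial u}{\partial\tau}=\mathcal Lu+\chi E_\tau(u,z),\qquad\frac{\partial z}{\partial\tau}=J_\tau z+r^{-\nu}(1-\chi^2)E_\tau(u,z).
\end{equation}
The first equation is written in the variable $\xi\in\RR^d$ and understood in the mild sense. The second is written in the variable $k$.

The characteristics of $\partial_\tau+\xi\cdot\nabla$ are the curves of constant $k$. For a continuous solution of (\ref{sys}), the function $r^{-\nu}(N+u)(\tau,k/r)$ is therefore $C^1$ in $\tau$. By (\ref{prof}), its derivative is $r^{-\nu}(Q(N)+DQ(N)u+\chi E_\tau)$. Multiplying by $\chi$ and adding the second equation, we see that (\ref{ansatz}) solves (\ref{eqtau}).

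\begin{lem}\label{Lerr}
Let $\|\cdot\|_w$ be the supremum norm on $\TT_r$ with weight $1/w$. There are $C,\kappa>0$ such that, for small $r$ and $|(u,z)|_\tau,|(u',z')|_\tau\le\delta\le1$,
\begin{align*}
&\|E_\tau(0,0)\|_w\le Cr^\kappa,\\
&\|E_\tau(u,z)-E_\tau(u',z')\|_w\le C(r^\kappa+\delta)\,|(u-u',z-z')|_\tau.
\end{align*}
\end{lem}
\begin{proof}
By Proposition \ref{P1} (i) and (ii), the trilinear form of $Q_r$ is bounded for $\|\cdot\|_w$ uniformly in $r$, and the quantum term in (\ref{eqtau}) is a bilinear form of norm $O(r^{\nu+1-d})$. It remains to estimate the three expressions
$$
Q_r(\bar N)-\chi Q(N),\qquad DQ_r(\bar N)(\chi u)-\chi DQ(N)u,\qquad(DQ_r(\bar N)-J_\tau)(r^\nu z).
$$
The first two vanish for $r|\xi|>\rho_0$, because $\chi$ is supported in $|k|\le\rho_0/3$. Elsewhere, insert $\phi(\cdot/R)$ in the four variables of each monomial. By Proposition \ref{P1} (i) and (iii) the errors are at most $CR^{-\kappa}w$ and $CR^{-\kappa}\|u\|_Xw$ respectively. If $12rR\le\rho_0$, then $\chi=1$ on the remaining supports. Each monomial contains an integrated factor $N$, so (iv) applies. The two norms are thus at most $C(R^{-\kappa}+R^{C+\mu}r^\kappa)$, multiplied by $\|u\|_X$ for the second. We take for $R$ a small negative power of $r$.

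With $Z=r^\nu z$, the integrand of the third expression is $(Z+Z_1)\bar N_2\bar N_3$ plus terms of the form $\pm\bar NZ_i\bar N_j$. By (i) it is at most $C\|Z\|_\infty\,w\,(w_1+w_2+w_3)$ in modulus. By (ii) its integral is at most $Cr^{\mu+1-d}|(0,z)|_\tau\,w$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Proposition \ref{P2}]
Fix $\gamma>0$ smaller than $\gamma_0$, $\kappa$ and $\nu-\mu$. By density, there is a finite dimensional space $Y\subset C_c^\infty(\RR^d)$ on which $P$ is an isomorphism onto $PX$. For $\epsilon>0$ choose $N_\epsilon\in C_c^\infty(\RR^d)$ with $N_\epsilon\ge0$ and $\|N_\epsilon-N\|_X\le\epsilon$.

Let $\mathcal B$ be the set of continuous maps $(u,z):[\tau_0,\infty)\to X\times C(\TT)$ such that
$$
|||(u,z)|||:=\sup_{\tau\ge\tau_0}e^{\gamma(\tau-\tau_0)}|(u,z)(\tau)|_\tau\le\delta.
$$
Given $(u,z)\in\mathcal B$, put $E(\tau)=E_\tau(u(\tau),z(\tau))$. By Lemma \ref{Lerr},
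$$
\|E(\tau)\|_w\le C(r_0^\kappa+\delta^2)e^{-\gamma(\tau-\tau_0)}.
$$
Let $y\in Y$ be determined by
$$
Pu_0=-\int_{\tau_0}^\infty S(\tau_0-s)P(\chi E)(s)\,ds,\qquad u_0=N_\epsilon-N+y.
$$
The solution of $\partial_\tau\tilde u=\mathcal L\tilde u+\chi E$ with $\tilde u(\tau_0)=u_0$ is then
\begin{align*}
\tilde u(\tau)=S(\tau-\tau_0)(1-P)u_0&+\int_{\tau_0}^\tau S(\tau-s)(1-P)(\chi E)(s)\,ds\\
&-\int_\tau^\infty S(\tau-s)P(\chi E)(s)\,ds.
\end{align*}
Let $\tilde z$ solve $\partial_\tau\tilde z=J_\tau\tilde z+r^{-\nu}(1-\chi^2)E$ with $\tilde z(\tau_0)=b$. The operators $J_\tau$ are bounded on $C(\TT)$ and continuous in $\tau$, and $J_\tau z\le0$ at every maximum point of $z$. They therefore generate contractions of $C(\TT)$. Since $w\le Cr^\mu$ on the support of $1-\chi^2$,
$$
r^{\nu-\mu}\|\tilde z(\tau)\|_\infty\le r^{\nu-\mu}\|b\|_\infty+C\int_{\tau_0}^\tau e^{-(\nu-\mu)(\tau-s)}\|E(s)\|_w\,ds.
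$$
With Lemma \ref{Llin} we obtain
$$
\|y\|_X+|||(\tilde u,\tilde z)|||\le C\big(\epsilon+r_0^{\nu-\mu}\|b\|_\infty+r_0^\kappa+\delta^2\big).
$$
In the same way, $(u,z)\mapsto(\tilde u,\tilde z)$ has Lipschitz constant at most $C(r_0^\kappa+\delta)$. The constants $C$ do not depend on $\delta$, $\epsilon$, $r_0$ or $b$.

Choose $\delta$, then $\epsilon$, then $r_0$ small. The map is a contraction of $\mathcal B$. Its fixed point solves (\ref{sys}) and depends continuously on $b$.

Put $V=N+u(\tau_0)=N_\epsilon+y$. The elements of $Y$ are supported in a fixed compact set, on which $N$ has a positive lower bound. Hence $V\ge0$ for $\delta$ and $\epsilon$ small. For small $r_0$ one has $\chi V=V$, so the initial datum is (\ref{data}). Finally (\ref{close}) follows from (\ref{ansatz}) and $(1-\chi)N\le Cr^{\nu-\mu}w$.
\end{proof}

\section{Behavior of $n$ at the blow-up time.}
Let $b>0$ and let $n$ be given by Proposition \ref{P2}. As long as $n$ is nonnegative it satisfies $\partial_tn\ge-Cn$, with $C$ bounded on compact subintervals of $[0,T)$. Hence $n$ remains positive, and $0<F\le Cw$. The next result replaces the exponent $\mu$ by $\nu$.

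\begin{prop}\label{P3}
Estimate (\ref{M2}) holds. Moreover, for some $\kappa>0$,
\begin{equation}\label{dn}
\Big|\frac{\partial n}{\partial\tau}\Big|\le C(r+|k|)^{-\nu}\big(\langle k/r\rangle^{-\kappa}+r^\kappa\big),\qquad|k|\le\rho_0.
\end{equation}
\end{prop}
\begin{proof}
Fix $\kappa\le\mu+1-d$ as in Proposition \ref{P1}, and define
$$
\Phi(\tau,k)=(r^2+|k|^2)^{-\nu/2}\big(2-\langle k/r\rangle^{-\kappa/2}\big),\qquad H(\tau)=\max_k\frac n\Phi.
$$
Then $\partial_\tau\Phi\ge0$, and $\partial_\tau\Phi\ge c\langle\xi\rangle^{-\kappa/2}\Phi$ for $|\xi|\ge1$.

By (\ref{eqtau}), $\partial_\tau n$ is an integral of cubic monomials with one factor $n$ and two factors $F$, and of quadratic monomials with one factor $n$ and one factor $r^\nu F$. We take as the factor $n$ the one evaluated at $k$, if there is one, and otherwise the one with the largest argument. By the momentum relation and (\ref{geo}), this factor is at most $CH\Phi(\tau,k)$. Proposition \ref{P1} (ii) and (iii) give
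\begin{equation}\label{dn2}
|\partial_\tau n|\le CH\Phi\,\big(\langle\xi\rangle^{-\kappa}+r^\kappa\big),\qquad|k|\le\rho_0.
\end{equation}
Now let $k$ be a maximum point of $n/\Phi$, and let $R$ be a large constant. There are three cases.

If $|\xi|\le R$, then $H\le C_R$, because $F\le Cw$.

If $|\xi|\ge R$ and $|k|\le\rho_0$, the term $H\partial_\tau\Phi$ absorbs the first term in (\ref{dn2}). Thus $\partial_\tau(n/\Phi)\le CHr^\kappa$.

If $|k|>\rho_0$, consider the part of the collision integral where $|k_3|\ge|k_2|$; the other part is treated in the same way. By (\ref{geo}), $|k_3|\ge c$, so $F_3\le Cr^\mu$ and $n+n_3\le CH$. Dropping negative terms, the integrand is at most $W_r$ times
$$
F_1F_2(n_3-n)+nF_2F_3+qr^\nu n_3F_2.
$$
The last two terms are at most $CHr^\mu w_2$, and their integral is at most $CHr^\kappa$. For the first term, the maximality of $n/\Phi$ at $k$ gives
$$
n_3-n\le H\big(\Phi(k_3)-\Phi(k)\big)\le CH(|k_1|+|k_2|).
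$$
Split according to whether $|k_1|+|k_2|\le\sqrt r$ or not, and use Proposition \ref{P1} (ii). The integral of this term is at most $CH(r^{1/2}+r^{\kappa/2})$.

The function $H$ is locally Lipschitz. We have shown that $H'\le Ce^{-\kappa\tau/2}H$ almost everywhere on $\{H>C_R\}$. Hence $H$ is bounded. This is (\ref{M2}), and (\ref{dn}) follows from (\ref{dn2}).
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem \ref{Main}]
Let $N$ be given by Theorem \ref{Tprof}, or by hypothesis if $d=3$, and let $n$ be given by Proposition \ref{P2}. The range $\tau\ge\tau_0$ corresponds to $0\le t<T=r_0^\alpha/\alpha$. Estimate (\ref{M1}) follows from (\ref{close}). It shows that $n(t,0)\to\infty$ as $t\uparrow T$. Estimate (\ref{M2}) is contained in Proposition \ref{P3}.

For $0<|k|\le\rho_0$ the right hand side of (\ref{dn}) is integrable in $\tau$, so $n(T,k)$ exists. Fix $R\ge1$ and, for small $k$, let $t_k$ be the time at which $r=|k|/R$. By (\ref{M1}), $|k|^\nu n(t_k,k)\to R^\nu N(R)$ as $k\to0$. By (\ref{dn}),
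$$
|k|^\nu|n(T,k)-n(t_k,k)|\le C(R^{-\kappa}+|k|^\kappa).
$$
Letting $k\to0$ and then $R\to\infty$ gives (\ref{M3}).
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Corollary \ref{Cor}]
The $L^p$ norm of $r_0^{-\nu}V(\cdot/r_0)$ is $O(r_0^{d/p-\nu})$, and $T\to0$ as $r_0\to0$. This proves (i).

For (ii), choose $c>0$ and $\beta\in\RR$ such that $b_0=ce^{-\beta\omega}$ has mass $\mathcal M_0$ and energy $\mathcal E_0$. For $\vartheta$ in a small closed disc of $\RR^2$ centered at $0$, add to $b_0$ a linear combination of $1$ and $\omega$, so as to obtain a positive function $b_\vartheta$ with mass and energy $(\mathcal M_0,\mathcal E_0)+\vartheta$.

By Proposition \ref{P2}, the datum (\ref{data}) built on $b_\vartheta$ has mass and energy $(\mathcal M_0,\mathcal E_0)+\vartheta+e(\vartheta)$, where $e$ is continuous and $|e|\le Cr_0^{d-\nu}$. For small $r_0$ the map $-e$ sends the disc into itself. By Brouwer's theorem it has a fixed point, which gives the required datum.
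\end{proof}

\section{Appendix}
\subsection{The dispersion relations (\ref{ex1}) and (\ref{ex2}).}
In both examples the critical points are those of $\{0,\pi\}^d$. They are nondegenerate and the minimum is attained only at $0$. Thus (H1) holds, and (H3) is clear. Since $\|p_\lambda\|_{\ell^2}$ is constant, (H2) holds as soon as $\|p_\lambda\|_{\ell^\infty}$ is integrable.

For (\ref{ex1}), $p_\lambda(m)=\prod_ij_{m_i}(\lambda)$, where
$$
j_m(\lambda)=\int_{-\pi}^\pi e^{i(mk-2\lambda(1-\cos k))}dk.
$$
By van der Corput's lemma, $|j_m(\lambda)|\le C\langle\lambda\rangle^{-1/3}$ uniformly in $m$. This gives (H2) for $d\ge4$.

For (\ref{ex2}), put $h(e)=\sqrt{\omega_0^2+e}$ and let $\zeta\in C_c^\infty((-\omega_0^2,\infty))$ be equal to $1$ on $[0,4d]$. By Fourier inversion,
$$
p_\lambda(m)=\int a_\lambda(s)\prod_{i=1}^dj_{m_i}(s)\,ds,\qquad a_\lambda(s)=\frac1{2\pi}\int e^{i(se-\lambda h(e))}\zeta(e)\,de.
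$$
Let $|\lambda|\ge1$. Since $h'>0$ and $h''\neq0$, one has $|a_\lambda|\le C|\lambda|^{-1/2}$. Moreover $|a_\lambda(s)|\le C(|s|+|\lambda|)^{-3}$ unless $s/\lambda$ lies in a fixed compact subset of $(0,\infty)$.

Each $j_m$ is the Fourier transform of a function bounded by $C(e(4-e))^{-1/2}\1_{0<e<4}$. By the Hausdorff--Young inequality, $j_m$ is bounded in $L^p(\RR)$ for every $p>2$, uniformly in $m$. Use this for two of the factors and the pointwise bound for the others. For every $\epsilon>0$ we obtain
$$
\|p_\lambda\|_{\ell^\infty}\le C_\epsilon|\lambda|^{-\frac12-\frac{d-2}3+\epsilon}+C|\lambda|^{-2},
$$
which is integrable at infinity when $d\ge4$ and $\epsilon<1/6$.

\end{document}
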